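\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hypersurfaces as sets of uniqueness]{Hypersurfaces as sets of uniqueness for multiple trigonometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42A63, 42B05; Secondary 42C10, 42C25, 58J35.}
\keywords{Sets of uniqueness; spherical convergence; multiple trigonometric series; eigenfunction expansions; spherical harmonics; heat semigroup.}

\begin{abstract}
We prove that, in every dimension, any countable union of $C^{1,1}$ hypersurfaces of the torus is a set of uniqueness for spherically convergent trigonometric series. In particular, so is a circle in $\mathbb{T}^{2}$. No condition is imposed on the coefficients. We also show that a series converging outside such a set to a square integrable function is its Fourier series. The proof rests on a sharp decay estimate for heat means at points where the partial sums are bounded, and on two maximum principles. It applies to eigenfunction expansions on any closed Riemannian manifold, and thus to series of spherical harmonics, under Bourgain's growth condition.
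\end{abstract}

\maketitle

\section{Introduction}

The uniqueness problem for trigonometric series goes back to Riemann and Cantor. In one variable, the theorems of Cantor and Young say that a series converging to zero outside a countable set is trivial, see \cite[Chap.~IX]{Zygmund}. In several variables, a set $E\subset\mathbb{T}^{d}=\mathbb{R}^{d}/2\pi\mathbb{Z}^{d}$ is called a \emph{set of uniqueness} for spherical convergence if
\[
\lim_{R\to\infty}\sum_{|n|\leq R}c_{n}e^{in\cdot x}=0\quad\text{for all }x\notin E
\]
forces all $c_{n}$ to vanish. That the empty set has this property is due to Shapiro \cite{Shapiro} and Cooke \cite{Cooke} for $d=2$, and to Bourgain \cite{Bourgain}, using a theorem of Connes \cite{Connes}, for every $d$. Ash and Wang extended Bourgain's theorem to integrable sums and to one exceptional point \cite{AW2000}. They later treated countable sets and the $H^{J}$-sets, such as the product of the Cantor set with $\mathbb{T}^{d-1}$ \cite{AW2002}. The surveys \cite{Ash,AW1997} discuss the open problems of the area.

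A point of $\mathbb{T}$ has codimension one, so the natural counterpart of a countable set is a countable union of hypersurfaces. As far as we know, it has remained undecided whether even a single circle in $\mathbb{T}^{2}$ is a set of uniqueness. The proofs just quoted use convergence through two of its consequences, a Cantor--Lebesgue theorem and Abel summability, and these cannot decide the question. Indeed, the Fourier coefficients of arc length on a circle satisfy $\sum_{|n|=R}|c_{n}|^{2}\to0$, and its Fourier series is Abel summable to zero off the circle.

In this article we settle the problem in all dimensions: \emph{every subset of a countable union of $C^{1,1}$ hypersurfaces of $\mathbb{T}^{d}$ is a set of uniqueness} (Theorem \ref{th:torus}). It suffices that the partial sums be bounded at each point outside the set and tend to zero almost everywhere, and zero may be replaced by any function in $L^{2}$. We deduce this from a theorem on eigenfunction series on closed manifolds (Theorem \ref{th:manifold}). The latter covers series of spherical harmonics, whose uniqueness theory was initiated by Rudin \cite{Rudin}.

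Section \ref{sec:heat} contains the estimate through which we exploit convergence. If the partial sums are bounded at a point at distance $s$ from the support of the distribution defined by the series, then the heat means at that point are $O(t^{-1/2}e^{-s^{2}/4t})$, exactly as in one variable. In Section \ref{sec:max} we show that the partial sums cannot be bounded on any portion of the support. The idea that a growth condition on the coefficients can replace continuity of the Riemann function is Bourgain's \cite{Bourgain}, who works with capacity and harmonic measure. We use instead the truncation method of elliptic theory \cite{KS}, which gives a short proof of his theorem along the way.

Hypersurfaces are removed in Section \ref{sec:hyp}. There the heat means at points on the normal lines act as an approximate heat semigroup on the hypersurface itself, to which a second maximum principle applies. The uniqueness theorems are proved in Section \ref{sec:uniq}, where we also discuss their limits.

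\section{Preliminaries}

Throughout, $M$ is a closed smooth Riemannian manifold of dimension $d\geq2$, and $k=d-1$. We write $\|\cdot\|$ for the $L^{2}$-norm and $\Delta$ for the Laplacian, both on $M$ and on $\mathbb{R}^{k}$. By separating real and imaginary parts, we may take all functions and distributions to be real.

\subsection{Eigenfunction series}
Let $0=\lambda_{0}<\lambda_{1}<\dots$ be the distinct eigenvalues of $A=(-\Delta)^{1/2}$ on $M$. An eigenfunction series is a formal sum $\sum_{j}f_{j}$ with $Af_{j}=\lambda_{j}f_{j}$. We set
\[
S_{R}(x)=\sum_{\lambda_{j}\leq R}f_{j}(x),\qquad S^{\ast}(x)=\sup_{R\geq0}|S_{R}(x)|.
\]
The sets $\{S^{\ast}\leq n\}$ are closed. Bourgain's growth condition is
\begin{equation}\label{eq:growth}
\|S_{R}\|=o(R),\qquad R\to\infty.
\end{equation}
It holds for the expansion of any function in $L^{2}$. Under \eqref{eq:growth}, the series converges to a distribution $f\in H^{-5/4}(M)$, and
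\begin{equation}\label{eq:growth2}
\|(1+\rho A)^{-3/2}f\|^{2}=3\rho\int_{0}^{\infty}\frac{\|S_{R}\|^{2}}{(1+\rho R)^{4}}\,dR=o(\rho^{-2}),\qquad\rho\to0^{+}.
\end{equation}
In particular,
\begin{equation}\label{eq:growth3}
\|(1-r^{2}\Delta)^{-1}f\|=o(1/r),\qquad r\to0^{+}.
\end{equation}
If $m\in C^{1}[0,\infty)$ vanishes at infinity, $m'\in L^{1}$, and $S^{\ast}(x)<\infty$, summation by parts gives
\begin{equation}\label{eq:abel}
\sum_{j}m(\lambda_{j})f_{j}(x)=-\int_{0}^{\infty}m'(R)S_{R}(x)\,dR.
\end{equation}
For rapidly decreasing $m$, the left side is the value at $x$ of the smooth function $m(A)f$.

\subsection{The wave and heat equations}
For an even $\theta\in C_{c}^{\infty}(\mathbb{R})$, put $\widehat{\theta}(\lambda)=\int\theta(\tau)\cos(\lambda\tau)\,d\tau$. Finite speed of propagation for the wave equation (see \cite{CGT}) means that, for every distribution $F$ on $M$,
\begin{equation}\label{eq:speed}
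\supp\theta\subset[-\rho,\rho]\quad\Longrightarrow\quad\supp\widehat{\theta}(A)F\subset\{x:\dist(x,\supp F)\leq\rho\}.
\end{equation}

We shall also need the short time form of the heat kernel \cite[Thm.~1.1]{Ludewig}. On a neighborhood of the diagonal, and for $0<t\leq1$,
\begin{equation}\label{eq:kernel}
p_{t}(x,x')=(4\pi t)^{-d/2}e^{-\dist(x,x')^{2}/4t}\,a(t,x,x'),
\end{equation}
where each derivative of $a$ in $(x,x')$ is bounded uniformly in $t$, and $a=1+O(t+\dist(x,x'))$. On the torus this is immediate from the periodization of the Gaussian.

\subsection{Hypersurfaces}
A set $\Sigma\subset M$ is a $C^{1,1}$ \emph{hypersurface} if, near each of its points and in suitable smooth coordinates, it is the graph of a function of $k$ variables with Lipschitz gradient. It need not be closed. We say that a set has \emph{finite $\ell$-content} if it can be covered by $O(\rho^{-\ell})$ balls of radius $\rho$ as $\rho\to0^{+}$. Every $C^{1,1}$ hypersurface is a countable union of compact sets of finite $(d-1)$-content.

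The following description of single layers is standard.

\begin{lemma}\label{lem:layer}
Let $\gamma$ have Lipschitz gradient on an open ball $B\subset\mathbb{R}^{k}$, and let $\sigma(z)=(z,\gamma(z))$. If $T\in H^{-5/4}(\mathbb{R}^{d})$ has compact support in $\sigma(B)$, there is $g\in H^{-3/4}(\mathbb{R}^{k})$ with compact support in $B$ such that $\sigma(\supp g)=\supp T$ and $\langle T,\Psi\rangle=\langle g,\Psi\circ\sigma\rangle$ for all smooth $\Psi$.
\end{lemma}

\begin{proof}
Composition with the map $(z,z_{d})\mapsto(z,z_{d}+\gamma(z))$, or with its inverse, locally preserves $L^{2}$ and $H^{2}$, hence $H^{5/4}$. We may therefore assume that $\gamma=0$. Then $T$ is a finite sum $\sum g_{j}\otimes\delta^{(j)}$, whose Fourier transform is a polynomial in $\xi_{d}$. Since $\int\xi_{d}^{2}(1+\xi_{d}^{2})^{-5/4}d\xi_{d}=\infty$, only $g=g_{0}$ can be non-zero. Finally, $\int(1+|\xi|^{2}+\xi_{d}^{2})^{-5/4}d\xi_{d}=c(1+|\xi|^{2})^{-3/4}$, so that $g\in H^{-3/4}$.
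\end{proof}

\section{Estimates for the heat semigroup}\label{sec:heat}

We begin with the decay of heat means away from the support. The proof uses the transmutation formula relating the heat and wave equations, as in \cite{CGT,Kannai}. What matters for us is the exact power of $t$ in the bound for $\mu_{t}'$.

\begin{lemma}\label{lem:decay}
Let $s>0$. There are smooth functions $\mu_{t}$ on $[0,\infty)$, $0<t<s/2$, such that
\begin{equation}\label{eq:mu}
|\mu_{t}(\lambda)|+|\mu_{t}'(\lambda)|\leq C_{N,s}\,t(1+t\lambda)^{-N}\quad\text{for all }N,
\end{equation}
and such that, for every distribution $F$ on $M$,
\begin{equation}\label{eq:decay}
(4\pi t)^{1/2}e^{s^{2}/4t}\,e^{t\Delta}F(x)=\mu_{t}(A)F(x)\quad\text{whenever }\dist(x,\supp F)\geq s.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in C^{\infty}(\mathbb{R})$ equal $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. In the formula
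\[
(4\pi t)^{1/2}e^{-t\lambda^{2}}=\int_{\mathbb{R}}e^{-\tau^{2}/4t}\cos(\lambda\tau)\,d\tau
\]
insert $1=b+(1-b)$, where $b(\tau)=\beta((|\tau|-s)/t)$. The function $(1-b)e^{-\tau^{2}/4t}$ is smooth, even, and supported in $|\tau|\leq s-t$. By \eqref{eq:speed}, it contributes nothing at $x$. Substituting $|\tau|=s+tv$ in the other term, we obtain \eqref{eq:decay} with
\[
\mu_{t}(\lambda)=2t\operatorname{Re}\Big(e^{is\lambda}\int_{\mathbb{R}}\beta(v)e^{-sv/2-tv^{2}/4}e^{it\lambda v}\,dv\Big).
\]
The functions $\beta(v)e^{-sv/2-tv^{2}/4}$ form a bounded subset of the Schwartz space, and \eqref{eq:mu} follows.
\end{proof}

We record three consequences, all for $t\to0^{+}$. First, let $f$ be given by a series satisfying \eqref{eq:growth}. By \eqref{eq:abel} and \eqref{eq:mu},
\begin{equation}\label{eq:muf}
|\mu_{t}(A)f(x)|\leq C_{s}S^{\ast}(x),\quad\text{and}\quad\mu_{t}(A)f(x)\to0\ \text{ if }S_{R}(x)\text{ converges}.
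\end{equation}
For the second assertion, subtract the limit from $S_{R}(x)$ in \eqref{eq:abel} and use $\mu_{t}(0)=O(t)$. Next, for $\varphi\in L^{2}(M)$,
\begin{equation}\label{eq:muphi}
\|\mu_{t}(A)\varphi\|_{H^{j}}=O(t^{1-j}),\qquad j=0,1,2.
\end{equation}
Finally, by Sobolev's inequality, every distribution $F$ satisfies, for some $N$,
\begin{equation}\label{eq:crude}
e^{t\Delta}F(x)=O(t^{-N}e^{-s^{2}/4t})\quad\text{uniformly for }\dist(x,\supp F)\geq s.
\end{equation}

In the rest of this section we work on $\mathbb{R}^{k}$, with the dual norms
\[
\|u\|_{t}=(\|u\|^{2}+t\|\nabla u\|^{2})^{1/2},\qquad\|g\|_{t}^{\ast}=\|(1-t\Delta)^{-1/2}g\|.
\]
Note that
\begin{equation}\label{eq:apriori}
\|g\|_{t}^{\ast}\leq t^{-3/8}\|g\|_{H^{-3/4}},\qquad0<t\leq1.
\end{equation}

\begin{lemma}\label{lem:schur}
Let $\kappa(y,z)$ be a compactly supported kernel such that $\kappa$ and $\nabla_{z}\kappa$ are continuous, and Lipschitz in $y$. Suppose that, almost everywhere,
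\begin{equation}\label{eq:gauss}
|\kappa|+t^{1/2}(|\nabla_{y}\kappa|+|\nabla_{z}\kappa|)+t|\nabla_{y}\nabla_{z}\kappa|\leq c\,t^{-k/2}e^{-|y-z|^{2}/16t}.
\end{equation}
Then, for $g\in H^{-1}(\mathbb{R}^{k})$, the function $u(y)=\langle g,\kappa(y,\cdot)\rangle$ satisfies $\|u\|_{t}\leq C_{k}c\|g\|_{t}^{\ast}$.
\end{lemma}

\begin{proof}
Let $w=(1-t\Delta)^{-1}g$. Then $\|w\|_{t}=\|g\|_{t}^{\ast}$ and $u(y)=\int(\kappa w+t\nabla_{z}\kappa\cdot\nabla w)\,dz$. Apply Young's inequality to this integral and to its gradient in $y$.
\end{proof}

The next result is a maximum principle. It shows that approximate control of the heat means of a distribution on its support alone makes the distribution a function.

\begin{proposition}\label{prop:L2}
There is an absolute constant $\varepsilon_{0}>0$ with the following property. Let $g\in H^{-3/4}(\mathbb{R}^{k})$ have compact support. Suppose that there are a constant $L$ and non-negative functions $b_{t}\in H^{1}(\mathbb{R}^{k})$, $0<t\leq t_{0}$, jointly continuous in $(t,y)$, such that
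\[
|e^{t\Delta}g|\leq b_{t}\ \text{ on }\supp g\qquad\text{and}\qquad\|b_{t}\|_{t}\leq L+\varepsilon_{0}\|g\|_{t}^{\ast}.
\]
Then $g\in L^{2}(\mathbb{R}^{k})$.
\end{proposition}

\begin{proof}
For $t>t_{0}$, let $b_{t}$ be one fixed non-negative test function that dominates all the $|e^{t\Delta}g|$, $t>t_{0}$, on $\supp g$. For $0<r\leq1$, set
\[
w_{r}=(1-r^{2}\Delta)^{-1}g=\int_{0}^{\infty}e^{-\tau}e^{\tau r^{2}\Delta}g\,d\tau,\qquad b=\int_{0}^{\infty}e^{-\tau}b_{\tau r^{2}}\,d\tau.
\]
Both integrands are $O(\tau^{-7/8})$ in $H^{1}$ as $\tau\to0^{+}$, so the integrals converge in $H^{1}$.

Let $w^{\varepsilon}$ and $b^{\varepsilon}$ be the same integrals taken over $\tau\geq\varepsilon$. They are continuous functions, and $|w^{\varepsilon}|\leq b^{\varepsilon}$ on $\supp g$. Thus $(\pm w^{\varepsilon}-b^{\varepsilon}-\varepsilon)_{+}$ vanishes near $\supp g$ and is annihilated by $g$. As $\varepsilon\to0^{+}$, it tends weakly in $H^{1}$ to $v_{\pm}=(\pm w_{r}-b)_{+}$. Hence
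\[
0=\langle g,v_{\pm}\rangle=\int(w_{r}v_{\pm}+r^{2}\nabla w_{r}\cdot\nabla v_{\pm}).
\]
Since $\pm w_{r}=v_{\pm}+b$ where $v_{\pm}>0$, the Cauchy--Schwarz inequality gives $\|v_{\pm}\|_{r^{2}}\leq\|b\|_{r^{2}}$. As $|w_{r}|\leq v_{+}+v_{-}+b$, we get
\begin{equation}\label{eq:wr}
\|w_{r}\|\leq3\|b\|_{r^{2}}\leq L'+3\varepsilon_{0}\int_{0}^{\infty}e^{-\tau}(1+\tau^{-1/2})\|g\|_{\tau r^{2}}^{\ast}\,d\tau,
\end{equation}
with $L'$ independent of $r$.

It remains to absorb the last term. Let
\[
W(r)=\sup_{0<\rho\leq r}(\rho/r)^{3/4}\|w_{\rho}\|,
\]
which is finite by \eqref{eq:apriori}. The identity $(1+x)^{-1}=\int_{0}^{1}(1+\theta x)^{-2}d\theta$ shows that $(\|g\|_{t}^{\ast})^{2}=\int_{0}^{1}\|w_{\sqrt{\theta t}}\|^{2}d\theta$. Since $\|g\|_{t}^{\ast}$ decreases with $t$, it follows that
\[
\|g\|_{\tau r^{2}}^{\ast}\leq2\max\{1,\tau^{-3/8}\}\,W(r).
\]
Because $1/2+3/8<1$, \eqref{eq:wr} becomes $\|w_{r}\|\leq L'+C_{0}\varepsilon_{0}W(r)$ with an absolute constant $C_{0}$. Take $\varepsilon_{0}=1/(2C_{0})$. For $\rho\leq r$ we then have
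\[
(\rho/r)^{3/4}\|w_{\rho}\|\leq L'+\tfrac12(\rho/r)^{3/4}W(\rho)\leq L'+\tfrac12W(r).
\]
Therefore $\|w_{r}\|\leq W(r)\leq2L'$ for all $r\leq1$, and $g\in L^{2}$.
\end{proof}

\section{A maximum principle for eigenfunction series}\label{sec:max}

In this section and the next one, we fix an eigenfunction series on $M$ that satisfies \eqref{eq:growth} and converges almost everywhere to a function $\varphi\in L^{2}(M)$. Let $f$ be its distributional sum, and put
\[
F=f-\varphi,\qquad K=\supp F.
\]
Then $F\in H^{-5/4}(M)$, and \eqref{eq:growth2} and \eqref{eq:growth3} hold for $F$ and for $\varphi$. Our aim is to prove that $K$ is empty, by excluding in turn several kinds of portions of $K$.

\begin{proposition}\label{prop:max}
If $U$ is open and $S^{\ast}$ is bounded on $K\cap U$, then $K\cap U=\emptyset$.
\end{proposition}

\begin{proof}
We may assume that $U$ is a small coordinate ball. Fix $\eta\in C_{c}^{\infty}(U)$, and an even $\theta\in C_{c}^{\infty}(-1,1)$ with integral $1$. For $0<\rho<r<1$, let
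\[
m(\lambda)=\frac{\widehat{\theta}(\rho\lambda)}{1+r^{2}\lambda^{2}},\qquad w=m(A)F,\qquad u=m(A)\varphi.
\]
The total variation of $m$ is bounded uniformly in $\rho$ and $r$. By \eqref{eq:abel}, $|w+u|\leq L$ on $K\cap U$, with $L$ independent of $\rho$ and $r$. By \eqref{eq:speed}, the function $(1-r^{2}\Delta)w=\widehat{\theta}(\rho A)F$ vanishes outside $K_{\rho}=\{x:\dist(x,K)\leq\rho\}$.

We first pass from $K$ to $K_{\rho}$. For small $\rho$, each point of $K_{\rho}\cap\supp\eta$ is within coordinate distance $c\rho$ of $K\cap U$, where $c$ depends only on the chart. On a fixed neighborhood $U'\Subset U$ of $\supp\eta$, define the Lipschitz functions
\[
h(x)=\max_{|y|\leq c\rho}\big(|w(x+y)-w(x)|+|u(x+y)-u(x)|\big),\qquad b=L+|u|+h.
\]
Then $|w|\leq b$ on $K_{\rho}\cap\supp\eta$. Moreover, almost everywhere,
\[
h(x)+|\nabla h(x)|\leq C\rho\max_{|y|\leq c\rho}\ \sum_{1\leq|\alpha|\leq2}\big(|\partial^{\alpha}w|+|\partial^{\alpha}u|\big)(x+y).
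\]
Apply Sobolev's inequality on the balls of radius $c\rho$ and integrate in $x$. This gives
\[
\|h\|_{H^{1}(U')}\leq C\sum_{j=0}^{d}\rho^{j+1}\big(\|w\|_{H^{j+2}}+\|u\|_{H^{j+2}}\big).
\]
Since $\widehat{\theta}$ decreases rapidly, \eqref{eq:growth2} yields
\[
\|w\|_{H^{j+2}}\leq C_{r}\rho^{-j}\|(1+\rho A)^{-3/2}F\|=o(\rho^{-j-1}),
\]
and similarly for $u$. Thus, for fixed $r$,
\begin{equation}\label{eq:h}
\|h\|_{H^{1}(U')}\to0\quad\text{as }\rho\to0^{+}.
\end{equation}

Now let $v=(w-b)_{+}$. The product $\eta^{2}v\,(1-r^{2}\Delta)w$ vanishes identically. Integrating by parts, and using $w=v+b\geq v$ where $v>0$, we find
\[
\int\eta^{2}v^{2}+r^{2}\int\nabla v\cdot\nabla(\eta^{2}v)\leq-r^{2}\int\nabla b\cdot\nabla(\eta^{2}v).
\]
Here
\begin{gather*}
\nabla v\cdot\nabla(\eta^{2}v)=|\nabla(\eta v)|^{2}-v^{2}|\nabla\eta|^{2},\\
|\nabla b\cdot\nabla(\eta^{2}v)|\leq|\nabla(\eta v)|^{2}+v^{2}|\nabla\eta|^{2}+\tfrac12\eta^{2}|\nabla b|^{2}.
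\end{gather*}
As $v\leq|w|$, we obtain $\|\eta v\|\leq C_{\eta}r(\|w\|+\|\nabla b\|_{L^{2}(U')})$. The same bound holds for $(-w-b)_{+}$. Hence
\[
\|\eta w\|\leq C_{\eta}\big(r\|w\|+\|b\|_{L^{2}(U')}+r\|\nabla b\|_{L^{2}(U')}\big).
\]
We have $\|u\|+r\|\nabla u\|\leq C\|\varphi\|$. Let $\rho\to0^{+}$ and use \eqref{eq:h}. For $w_{r}=(1-r^{2}\Delta)^{-1}F$, we get
\[
\|\eta w_{r}\|\leq C_{\eta}'(r\|w_{r}\|+L+\|\varphi\|).
\]
By \eqref{eq:growth3}, $\eta w_{r}$ remains bounded in $L^{2}$ as $r\to0^{+}$.

The expansion of $(1-r^{2}\Delta)^{-1}f$ converges in $L^{2}$. By \eqref{eq:abel}, this function is therefore equal almost everywhere to
\[
\int_{0}^{\infty}\frac{2r^{2}R}{(1+r^{2}R^{2})^{2}}\,S_{R}(x)\,dR,
\]
which tends to $\varphi(x)$ almost everywhere. Also, $(1-r^{2}\Delta)^{-1}\varphi\to\varphi$ in $L^{2}$. So, along a sequence $r\to0^{+}$, $\eta w_{r}$ tends to zero almost everywhere, and hence weakly in $L^{2}$. Since $w_{r}\to F$ in the sense of distributions, $\eta F=0$.
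\end{proof}

Sets of codimension two are removed by the growth condition alone. The argument is that of Agmon and H\"ormander \cite{AH}.

\begin{proposition}\label{prop:thin}
If $U$ is open and $K\cap U$ has finite $(d-2)$-content, then $K\cap U=\emptyset$.
\end{proposition}

\begin{proof}
Let $\psi\in C_{c}^{\infty}(U)$. Choose cutoffs $\chi_{\rho}$ equal to $1$ near $K\cap\supp\psi$, supported within distance $\rho$ of this set, and with derivatives of order $j$ of size $O(\rho^{-j})$. Their supports have measure $O(\rho^{2})$. By \eqref{eq:growth3},
\[
|\langle F,\psi\rangle|=|\langle F,\chi_{\rho}\psi\rangle|\leq\|(1-\rho^{2}\Delta)^{-1}F\|\,\|(1-\rho^{2}\Delta)(\chi_{\rho}\psi)\|=o(1/\rho)\,O(\rho),
\]
which tends to zero.
\end{proof}

\section{Removability of hypersurfaces}\label{sec:hyp}

We keep the assumptions of Section \ref{sec:max}. If a portion of $K$ lies in an exceptional hypersurface, nothing is known about the partial sums on that portion. We shall use instead their values at a fixed distance along the normals. The normals may themselves lie in other exceptional hypersurfaces, but this happens only over a set of codimension two.

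\begin{proposition}\label{prop:hyp}
Suppose that $S^{\ast}$ is finite outside the union of countably many compact sets $E_{i}$ of finite $(d-1)$-content. If $U$ is open and $K\cap U$ is contained in a $C^{1,1}$ hypersurface $\Sigma$, then $K\cap U=\emptyset$.
\end{proposition}

\begin{proof}
Suppose that $p\in K\cap U$.

(a) \emph{Distances from the normals.} Choose smooth coordinates $(z,z_{d})$ centered at $p$ in which the metric at $p$ is the identity, and in which $\Sigma$ is parametrized near $p$ by $\sigma(z)=(z,\gamma(z))$ with $\gamma(0)=0$ and $\nabla\gamma(0)=0$. Let $\nu(z)$ be the upward unit normal at $\sigma(z)$. It is a Lipschitz function of $z$.

Let $\delta>0$ be small, $B=\{|z|<4\delta\}$, and $Q=B\times(-4\delta,4\delta)$. We may assume that $K\cap Q\subset\sigma(B)$. The constants in the terms $O(\delta)$ below depend only on $M$, $\Sigma$, and the chart, and $\delta$ is fixed small enough in terms of these. The map
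\[
x(y,s)=\exp_{\sigma(y)}(s\nu(y)),\qquad y\in B,\quad0<s<\delta,
\]
is Lipschitz, with differential $I+O(\delta)$ almost everywhere. It is therefore bi-Lipschitz. For fixed $s$ and for $y,z\in B$, define $q$ by
\[
\dist(x(y,s),\sigma(z))^{2}=s^{2}+|y-z|^{2}+q(y,z).
\]
Clearly $q(y,y)=0$. The geodesic from $x(y,s)$ to $\sigma(y)$ is normal to $\Sigma$, so $\nabla_{z}q(y,y)=0$. Consequently $\nabla_{y}q(y,y)=0$ at each point $y$ where $x(\cdot,s)$ is differentiable.

The squared distance is smooth near $(p,p)$, and its mixed Hessian at that point is $-2I$. Since $\partial_{y_{i}}x=e_{i}+O(\delta)$ and $\partial_{z_{j}}\sigma=e_{j}+O(\delta)$, the chain rule gives $\nabla_{y}\nabla_{z}q=O(\delta)$. Integrating from the diagonal, we obtain
\begin{equation}\label{eq:q}
\begin{gathered}
|\nabla_{y}\nabla_{z}q|=O(\delta),\qquad|\nabla_{y}q|+|\nabla_{z}q|=O(\delta)|y-z|,\\
|q|=O(\delta)|y-z|^{2}.
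\end{gathered}
\end{equation}
In particular, $x(y,s)$ has distance $s$ from $\sigma(B)$.

Choose $\chi_{1}\in C_{c}^{\infty}(Q)$ equal to $1$ where $|z|\leq3\delta$ and $|z_{d}|\leq3\delta$. For $|y|<\delta$ and $s<\delta/4$, we then have
\begin{equation}\label{eq:far}
\dist(x(y,s),\supp(1-\chi_{1}))\geq\delta,\qquad\dist(x(y,s),K)\geq s.
\end{equation}
By Lemma \ref{lem:layer}, there is $g_{1}\in H^{-3/4}(\mathbb{R}^{k})$, compactly supported in $B$, such that $\langle\chi_{1}F,\Psi\rangle=\langle g_{1},\Psi\circ\sigma\rangle$. The set
\[
K'=\{y:|y|<\delta,\ \sigma(y)\in K\}=\{|y|<\delta\}\cap\supp g_{1}
\]
is non-empty and locally compact.

(b) \emph{Choice of a portion.} The space $K'\times(0,\delta/4)$ is covered by the preimages under $x$ of the closed sets $E_{i}$ and $\{S^{\ast}\leq n\}$. By Baire's theorem, there are an open ball $V\subset\{|y|<\delta\}$ meeting $K'$ and an open interval $J$ such that $x$ maps $(K'\cap V)\times J$ into one of these sets.

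Suppose that it is some $E_{i}$. Then $(K'\cap V)\times J$ has finite $(d-1)$-content, so $K'\cap V$ has finite $(d-2)$-content. This contradicts Proposition \ref{prop:thin}, applied to $V\times(-4\delta,4\delta)$. Hence $S^{\ast}\circ x$ is bounded on $(K'\cap V)\times J$.

By Fubini's theorem, we can fix $s\in J$ such that $S_{R}(x(y,s))$ converges for almost every $y\in B$. From now on we write $x(y)=x(y,s)$.

(c) \emph{An approximate heat semigroup on $\Sigma$.} Let $G_{t}$ be the heat kernel of $\mathbb{R}^{k}$. For $y,z\in B$, set
\[
\kappa_{t}(y,z)=(4\pi t)^{1/2}e^{s^{2}/4t}p_{t}(x(y),\sigma(z)).
\]
By \eqref{eq:kernel},
\[
\kappa_{t}(y,z)=G_{t}(y-z)\,a(t,x(y),\sigma(z))\,e^{-q(y,z)/4t}.
\]
Fix $\zeta\in C_{c}^{\infty}(B)$, $0\leq\zeta\leq1$, equal to $1$ near $\supp g_{1}\cup\{|y|\leq\delta\}$. For $t\leq\delta^{2}$, we have $a=1+O(\delta)$, and each derivative falling on $a$ gains a factor $t^{1/2}\leq\delta$ in \eqref{eq:gauss}. The same is true of derivatives falling on $\zeta$, once $t$ is small enough. Together with \eqref{eq:q}, this shows that for $0<t\leq t_{0}$ the kernel
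\begin{equation}\label{eq:diff}
\zeta(y)\zeta(z)\big(\kappa_{t}(y,z)-G_{t}(y-z)\big)\quad\text{satisfies \eqref{eq:gauss} with }c=O(\delta).
\end{equation}

Split $F=\chi_{1}F+(1-\chi_{1})F$ on the left side of \eqref{eq:decay}, which applies by \eqref{eq:far}. The second piece is estimated by \eqref{eq:crude}, with $\delta$ in place of $s$. Uniformly for $|y|<\delta$, we obtain
\begin{equation}\label{eq:key}
\langle g_{1},\kappa_{t}(y,\cdot)\rangle=\mu_{t}(A)f(x(y))-u_{t}(y)+o(1),\qquad t\to0^{+},
\end{equation}
where $u_{t}(y)=\mu_{t}(A)\varphi(x(y))$.

Integration along the normals gives the trace inequality
\[
\int_{B}|\Psi(x(y))|^{2}\,dy\leq C\|\Psi\|\,\|\Psi\|_{H^{1}}.
\]
Apply it to $\mu_{t}(A)\varphi$ and to its first derivatives. By \eqref{eq:muphi},
\begin{equation}\label{eq:ut}
\|u_{t}\|_{L^{2}(B)}=O(t^{1/2}),\qquad\|\zeta u_{t}\|_{t}=O(1).
\end{equation}
By \eqref{eq:muf}, \eqref{eq:key}, and (b), after decreasing $t_{0}$ if necessary, there is $L$ such that
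\begin{equation}\label{eq:onK}
|\langle g_{1},\kappa_{t}(y,\cdot)\rangle|\leq L+|u_{t}(y)|,\qquad y\in K'\cap V,\quad0<t\leq t_{0}.
\end{equation}

(d) \emph{The density is square integrable.} Choose $\chi\in C_{c}^{\infty}(V)$, $0\leq\chi\leq1$, equal to $1$ on an open ball $V'$ that meets $K'$. Let $g=\chi g_{1}$, so that $\supp g\subset K'\cap V$. For $y\in V$,
\[
e^{t\Delta}g(y)=\chi(y)\langle g_{1},\kappa_{t}(y,\cdot)\rangle+v_{t}(y)+\widetilde{v}_{t}(y),
\]
where
\begin{align*}
v_{t}(y)&=\zeta(y)\big\langle g_{1},(\chi-\chi(y))\,\kappa_{t}(y,\cdot)\big\rangle,\\
\widetilde{v}_{t}(y)&=\zeta(y)\big\langle g,\,G_{t}(y-\cdot)-\kappa_{t}(y,\cdot)\big\rangle.
\end{align*}
A factor $\zeta(z)$ may be inserted in both kernels without changing the pairings. Since $|\chi(z)-\chi(y)|\leq C|z-y|$, the first kernel then satisfies \eqref{eq:gauss} with $c=Ct^{1/2}$. Lemma \ref{lem:schur}, \eqref{eq:apriori}, and \eqref{eq:diff} give
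\[
\|v_{t}\|_{t}\leq Ct^{1/2}\|g_{1}\|_{t}^{\ast}\leq C't^{1/8},\qquad\|\widetilde{v}_{t}\|_{t}\leq O(\delta)\|g\|_{t}^{\ast}.
\]
In view of \eqref{eq:ut} and \eqref{eq:onK}, and because $\delta$ is small, the functions
\[
b_{t}=\zeta(L+|u_{t}|)+|v_{t}|+|\widetilde{v}_{t}|
\]
satisfy the hypotheses of Proposition \ref{prop:L2}. Thus $g\in L^{2}$.

(e) \emph{The density vanishes.} For $y\in V'$, we have $\langle g_{1}-g,\kappa_{t}(y,\cdot)\rangle\to0$, because $g_{1}-g\in H^{-1}$ vanishes near $y$. By the choice of $s$, the second part of \eqref{eq:muf} applies at $x(y)$ for almost every $y$. Hence \eqref{eq:key} and \eqref{eq:ut} show that, along a sequence $t\to0^{+}$,
\[
\int_{B}\kappa_{t}(y,z)g(z)\,dz\to0\quad\text{for almost every }y\in V'.
\]
By \eqref{eq:diff}, $\kappa_{t}$ has a Gaussian majorant, and $\int\zeta(z)\kappa_{t}(y,z)\,dz\geq1/2$ for small $t$. It follows that $g(y)=0$ at almost every Lebesgue point $y\in V'$ of $g$. So $g_{1}=0$ on $V'$, although $V'$ meets $\supp g_{1}$. This contradiction finishes the proof.
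\end{proof}

\section{Sets of uniqueness}\label{sec:uniq}

The local results now combine through the classical category argument.

\begin{theorem}\label{th:manifold}
Let $M$ be a closed Riemannian manifold, and let $E\subset M$ be contained in a countable union of $C^{1,1}$ hypersurfaces. Suppose that the eigenfunction series $\sum_{j}f_{j}$ satisfies:
\begin{itemize}
\item[(i)] $\|S_{R}\|=o(R)$;
\item[(ii)] $\sup_{R}|S_{R}(x)|<\infty$ for every $x\notin E$;
\item[(iii)] $S_{R}\to\varphi$ almost everywhere, where $\varphi\in L^{2}(M)$.
\end{itemize}
Then $\sum_{j}f_{j}$ is the eigenfunction expansion of $\varphi$.
\end{theorem}

\begin{proof}
Cover $E$ by countably many compact sets $E_{i}$, each of finite $(d-1)$-content and contained in a $C^{1,1}$ hypersurface. Suppose that $K=\supp(f-\varphi)$ is not empty. It is covered by the closed sets $E_{i}$ and $\{S^{\ast}\leq n\}$. By Baire's theorem, some non-empty portion $K\cap U$, with $U$ open, lies in one of them. This contradicts Proposition \ref{prop:hyp} or Proposition \ref{prop:max}. Hence $f=\varphi$.
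\end{proof}

On the round sphere the theorem takes the following form.

\begin{corollary}
Let $Y_{n}$ be spherical harmonics of degree $n$ on $\mathbb{S}^{d}$ with $\|Y_{n}\|=o(\sqrt{n})$. If $\sum_{n}Y_{n}$ converges to zero outside a countable union of $C^{1,1}$ hypersurfaces, then $Y_{n}=0$ for all $n$.
\end{corollary}

On the torus, condition (i) is automatic. We use the theorem of Connes \cite{Connes}: for every non-empty open set $U\subset\mathbb{T}^{d}$, there is a constant $C_{U}$ such that
\begin{equation}\label{eq:connes}
\|P\|_{L^{2}(\mathbb{T}^{d})}\leq C_{U}\|P\|_{L^{2}(U)}
\end{equation}
for all trigonometric polynomials $P$ whose frequencies lie on one sphere centered at the origin.

\begin{theorem}\label{th:torus}
Let $E\subset\mathbb{T}^{d}$ be contained in a countable union of $C^{1,1}$ hypersurfaces, and let $c_{n}$, $n\in\mathbb{Z}^{d}$, be arbitrary complex numbers. Suppose that the sums
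\[
S_{R}(x)=\sum_{|n|\leq R}c_{n}e^{in\cdot x}
\]
are bounded at every $x\notin E$ and converge almost everywhere to a function $\varphi\in L^{2}(\mathbb{T}^{d})$. Then the $c_{n}$ are the Fourier coefficients of $\varphi$. In particular, $E$ is a set of uniqueness for spherical convergence.
\end{theorem}

\begin{proof}
The set $E$ is meager, so some $\{S^{\ast}\leq n\}$ contains a ball $U$. The polynomials $P_{m}(x)=\sum_{|n|^{2}=m}c_{n}e^{in\cdot x}$ are then uniformly bounded on $U$, and they tend to zero almost everywhere. By dominated convergence and \eqref{eq:connes}, $\|P_{m}\|\to0$. Therefore $\|S_{R}\|^{2}=\sum_{m\leq R^{2}}\|P_{m}\|^{2}=o(R^{2})$, and Theorem \ref{th:manifold} applies. The last assertion follows because $E$ has measure zero.
\end{proof}

\begin{corollary}
Circles in $\mathbb{T}^{2}$, spheres in $\mathbb{T}^{d}$, zero sets of non-zero real analytic functions on $\mathbb{T}^{d}$, and all countable unions of such sets are sets of uniqueness for spherical convergence.
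\end{corollary}

\begin{proof}
Each zero of a non-zero real analytic function is a regular zero of one of its partial derivatives, of some order $\geq0$. The regular zeros of each derivative form a smooth hypersurface.
\end{proof}

We close with some comments on the hypotheses of Theorem \ref{th:torus}.

\begin{remark}
Convergence cannot be weakened to summability. The series $\sum_{n_{1}\in\mathbb{Z}}e^{in_{1}x_{1}}$ has bounded partial sums at each point off the hypersurface $\{x_{1}=0\}$, and it is Ces\`aro summable to zero there, of every positive order.

The theorem also does not extend to all closed sets of Hausdorff dimension $d-1$. By a theorem of Ivashev-Musatov \cite{IM}, there is a closed set $Z\subset\mathbb{T}$ of Hausdorff dimension zero outside which a non-trivial trigonometric series converges to zero. Regarded as a series on $\mathbb{T}^{d}$, it converges to zero outside $Z\times\mathbb{T}^{d-1}$.

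Two questions remain open here. Our proof uses that the normal field is Lipschitz, and we do not know whether all $C^{1}$ or Lipschitz hypersurfaces are sets of uniqueness. Also, for everywhere convergent series, Ash and Wang \cite{AW2000} allow the sum to be merely integrable, whereas with exceptional hypersurfaces we have only treated $\varphi\in L^{2}$.
\end{remark}

\end{document}
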